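\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\define}{\textbf}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

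\begin{document}

\title[Fukaya categories of crepant resolutions]{Fukaya categories of crepant resolutions and mirror symmetry for quotients of the quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a McKay correspondence for Fukaya categories of compact Calabi-Yau threefolds. On Lagrangian spheres which avoid the orbifold locus and an ample divisor, the categories of $[X/\Gamma]$ and of any projective crepant resolution are two fibers of one family. We use this to find the homological mirror of $\Gamma$-$\Hilb(X)$, where $X$ is the Fermat quintic and $\Gamma \subseteq A_5$, for very general K\"ahler classes near the orbifold class. If $\Gamma$ contains no Klein four-group, the mirror is a deformation of the $\Gamma$-Hilbert scheme of the mirror quintic. Otherwise it is not, and it is instead a deformation of a twisted derived category. This answers a question of Stapledon for the quintic.
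\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kontsevich's homological mirror symmetry conjecture \cite{Kon} identifies the Fukaya category of a Calabi-Yau manifold with the derived category of its mirror. It has been established for the quintic threefold by Nohara and Ueda \cite{NU} and Sheridan \cite{Sh15}, for generalized Greene-Plesser mirrors by Sheridan and Smith \cite{SS}, and for a large class of Batyrev pairs by Ganatra, Hanlon, Hicks, Pomerleano and Sheridan \cite{GHHPS}. These proofs start from a subvariety of a torus and add a toric boundary. Any exceptional divisors are part of that boundary.

Stapledon \cite{Sta} proposed mirror pairs of another kind. Let $X$ and $X^*$ be Batyrev mirrors, and let $\Gamma$ be a finite group of lattice automorphisms of determinant one which preserves them. He proved that the cohomologies of equivariant crepant toric resolutions are mirror as representations of $\Gamma$. He then asked whether crepant resolutions $Z$ and $Z^*$ of the two quotients satisfy homological mirror symmetry \cite[Section~6]{Sta}. Here the fixed loci pass through the torus, and the stabilizers may be non-abelian.

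On the algebraic side, Bridgeland, King and Reid \cite{BKR} allow one to replace a threefold $Z^*$ by an orbifold. The symplectic counterpart should be a categorical form of the open crepant resolution conjecture. That conjecture has been studied for disc potentials of toric orbifolds in \cite{CR, BCR, CCLT, Yu}, and Lekili \cite{Lek} has observed a related pattern in wrapped Fukaya categories of some non-compact examples. We know of no such result for compact Calabi-Yau threefolds.

Our first result supplies one. Let $\Gamma$ be any finite group of volume-preserving automorphisms of a projective Calabi-Yau threefold $X$, and let $Z$ be any projective crepant resolution of $X/\Gamma$, with exceptional divisors $E_1, \ldots, E_m$. Fix finitely many Lagrangian spheres in the smooth locus of $X/\Gamma$, away from a suitable ample divisor. In Theorem~\ref{t:mckay}, we construct a family $\cC$ of $A_\infty$ categories with parameters $r_1, \ldots, r_m$, and a mirror map $\sigma_i = r_i(1 + \cdots)$, such that
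\[
\cC|_{r = 0} = \cF([X/\Gamma]) \qquad \text{and} \qquad \cC|_{r = \sigma} = \cF(Z).
\]
There is no hypothesis on the stabilizers, and no hard Lefschetz condition.

Our second result concerns Stapledon's main example. Let $X$ be the Fermat quintic, let $\tilde{X}^*$ be the mirror quintic, let $\Gamma \subseteq A_5$, and set $Z = \Gamma$-$\Hilb(X)$ and $Z^* = \Gamma$-$\Hilb(\tilde{X}^*)$. Give $Z$ a very general K\"ahler class close to the orbifold class. In Theorem~\ref{t:hms}, we prove that
\[
D^\pi \cF(Z) \simeq D^b(Z') \quad \text{for a deformation $Z'$ of $Z^*$}
\]
if and only if $\Gamma$ does not contain $\Z_2 \times \Z_2$. Thus the answer is positive for the following non-trivial groups, where the Hodge numbers are those of \cite[Section~8]{Sta}.
\[
\begin{array}{c|ccccc}
\Gamma & \Z_2 & \Z_3 & \Z_5 & \Sym_3 & D_5 \\ \hline
(h^{1,1}(Z), h^{2,1}(Z)) & (3,59) & (5,49) & (1,21) & (5,33) & (3,19)
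\end{array}
\]
For $\Z_2 \times \Z_2$, $A_4$ and $A_5$, the Fukaya category is a smooth and proper deformation of the derived category of the mirror orbifold twisted by the spin double cover. This is discrete torsion in the sense of \cite{VW}. The dichotomy agrees with the parity condition which Ebeling and Gusein-Zade \cite{EGZ} found for Euler characteristics and Hodge numbers.

The main difficulty is that a holomorphic polygon in $Z$ can carry trees of spheres wherever it crosses an exceptional divisor. These trees are not regular, and we do not compute their contributions. We cut the polygon along small circles around the crossings, and show by induction on area that every count is a power series in $m$ universal series $\sigma_i$. The constant term is the count for the orbifold.

We should be clear about the scope of these results. Our Fukaya categories have finitely many Lagrangian spheres as objects, and are built from transverse counts up to each energy level. We do not compare them with virtual constructions. Since the category in Theorem~\ref{t:hms} is smooth, a theorem of Ganatra \cite[Theorem~1]{Gan} shows that it split-generates any larger Fukaya category which satisfies his axioms. We do not compute the mirror map, and we do not treat the opposite direction, in which $Z^*$ is the symplectic manifold.

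\medskip
\noindent
{\it Notation and conventions.}
Let $\F$ be the ultrapower of $\C$ by a non-principal ultrafilter on the positive integers. Let $K$ be the algebraic closure of $\F((T))$, and let $\Lambda$ be the Novikov field over $\F$ in the variable $T$. All three fields are abstractly isomorphic to $\C$. We write $D^\pi$ for the split-closed derived category, and $J_0$ for the given complex structure on a variety. Holomorphic spheres are non-constant.

\section{Fukaya categories of Lagrangian spheres}\label{s:fukaya}

In this section, we fix the geometric setting and say which Fukaya categories we use.

Let $X$ be a smooth, projective threefold with a holomorphic volume form, and let $\Gamma$ be a finite group acting faithfully and preserving that form. The locus $S \subseteq X$ of points with non-trivial stabilizer has dimension at most one. Let $\pi: Z \rightarrow X/\Gamma$ be a projective crepant resolution. Its exceptional locus is a divisor $E = E_1 \cup \cdots \cup E_m$, and $X \setminus S \rightarrow Z \setminus E$ is a $\Gamma$-covering.

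Let $D \subseteq X$ be an invariant, reduced, ample divisor with smooth components, such that no component of $D/\Gamma$ is uniruled. Let $\omega_X$ be an invariant K\"ahler form in the class of $D$. A K\"ahler potential with logarithmic poles gives it an invariant primitive $\theta$ on $X \setminus D$. For a $2$-chain $u$ in $Z$ with boundary away from $E$ and $\pi^{-1}(D/\Gamma)$, set
\[
\ell(u) = u \cdot \pi^*(D/\Gamma) \in \tfrac{1}{|\Gamma|}\Z, \qquad a(u) = (u \cdot E_1, \ldots, u \cdot E_m) \in \Z^m.
\]

A Lagrangian sphere $\tilde{L} \subseteq X \setminus D$ is \define{free} if it is disjoint from $\gamma \tilde{L}$ for all $\gamma \ne 1$. It then projects to an embedded sphere $L \subseteq Z \setminus E$. Fix finitely many free spheres, and a neighborhood of $S$ whose closure misses them.

\begin{lemma}\label{l:forms}
Suppose that $-\sum \epsilon_i E_i$ is $\pi$-ample. After scaling $\epsilon \in \R^m$ by any small enough positive number, there is a closed ball $\Delta$ centered at $\epsilon$, and there are K\"ahler forms $\omega_{\epsilon'}$ on $Z$, for $\epsilon' \in \Delta$, which equal $\omega_X$ outside the given neighborhood. For chains with boundary outside it,
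\begin{equation}\label{e:area}
\omega_{\epsilon'}(u) = \ell(u) - \epsilon' \cdot a(u) + \int_{\partial u} \theta.
\end{equation}
\end{lemma}
\begin{proof}
Invariant local potentials of $\omega_X$ descend to continuous, strictly plurisubharmonic functions on $X/\Gamma$. Smoothing them inside the neighborhood \cite{Var} gives a K\"ahler form $\omega'$ on the complex space $X/\Gamma$. Choose metrics on the bundles $\mathcal{O}(-E_i)$ which are trivial outside the neighborhood, with curvature forms $\Theta_i$. By relative ampleness and a partition of unity on $X/\Gamma$, we can make $\sum \epsilon_i \Theta_i$ positive on $\ker d\pi$. Now take $\omega_{\epsilon'} = \pi^*\omega' + \sum \epsilon'_i \Theta_i$.
\end{proof}

We call such an $\epsilon$ \define{admissible}, and fix one. The next lemma is a standard use of neck stretching; compare Welschinger \cite{Wel}.

\begin{lemma}\label{l:stretch}
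Let $L$ be a Lagrangian sphere in $X$ or $Z$, and let $A > 0$. Take an almost complex structure which is generic in a collar just outside a Weinstein neighborhood of $L$, and stretch the neck sufficiently. Then there is no non-constant disc with boundary on $L$, and no sphere meeting $L$, of area at most $A$. All structures obtained in this way lie in one path component of the open set of structures with this property.
\end{lemma}
\begin{proof}
The neighborhood is exact, so such curves cannot stay inside it. In the limit \cite{BEHWZ}, they would give a curve with at least one puncture in the complement of $L$, and hence a simple one. For a small perturbation of the round metric, the Reeb orbits of bounded action on the unit cotangent bundle of $S^3$ have Conley-Zehnder index at least $2$. In dimension six with $c_1 = 0$, the simple curve therefore has index at most $-2$. It crosses the collar, so it does not exist for a generic structure, or along a generic path.
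\end{proof}

Let $\cR$ be the ring of series $\sum c_{\ell,a} T^\ell r^a$, with $c_{\ell,a} \in \F$, $\ell \in \frac{1}{|\Gamma|}\Z$ and $a \in \Z^m$, such that $\ell - \epsilon' \cdot a$ is bounded below on the support, uniformly in $\epsilon' \in \Delta$. The \define{weight} of $T^\ell r^a$ is $\ell - \epsilon \cdot a$. Since $\Delta$ is a ball, an element of $\cR$ has finitely many terms below any given weight. Let $\cR^+ \subseteq \cR$ be the subring of series in which all $a_i \ge 0$. It is also a subring of $K[[r_1, \ldots, r_m]]$.

We now follow \cite[Sections~8--12]{Sei}. Choose gradings and spin structures, and fix consistent Hamiltonian perturbations supported near the spheres. For each positive integer $A$, choose consistent domain-dependent almost complex structures on $Z$, tamed by all the $\omega_{\epsilon'}$. Along a boundary component labelled $L$, they should lie in the path component of Lemma~\ref{l:stretch}. Perturb the data slightly to make them generic. Spheres then bubble off in codimension two \cite{HS}, and discs of area at most $A$ do not bubble off. Let $\mu_A^k$ count the rigid polygons $u$ with $k$ inputs and energy at most $A$, with coefficient $\pm T^{\ell(u)} r^{a(u)}$.

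By \eqref{e:area}, the $\omega_{\epsilon'}$-energy of $u$ differs from $\ell - \epsilon' \cdot a$ by at most a constant $c_k$ independent of $A$. So $\ell - \epsilon' \cdot a \ge -c_k$ for all terms of $\mu_A^k$. A given coefficient of a given $A_\infty$ relation is thus a fixed finite sum, and it vanishes for large $A$. As $A$ varies, each coefficient of $\mu_A^k$ defines an element of $\F$. We obtain an uncurved $A_\infty$ category $\cF(Z)$ over $\cR$. By the usual continuation maps, it is independent of the choices up to quasi-isomorphism. Setting $r_i = T^{-\epsilon_i}$ gives the category $\cF(Z, \omega_\epsilon)$ over $\Lambda$. The ultrapower is only a convenient way of letting $A$ tend to infinity.

We define $\cF(X)$ in the same way, using structures equal to $J_0$ at all points of $D$, and counting $u$ with $\pm T^{u \cdot D}$. The spheres inside $D$ are countable in number and do no harm. This category is a deformation over $\F[[T]]$ of the exact Fukaya category of $X \setminus D$. The group $\Gamma$ permutes the objects $\gamma \tilde{L}$ freely, so the data can be chosen equivariantly. The orbifold category $\cF([X/\Gamma])$ is the resulting orbit category, with
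\[
\hom(L, L') = \bigoplus_{\gamma \in \Gamma} \hom_{\cF(X)}(\tilde{L}, \gamma \tilde{L}').
\]

\section{Almost complex structures near the exceptional divisor}\label{s:adapted}

Here we construct perturbation data which can be used on $X$ and $Z$ at once. They are integrable near a general point of $E$, and generic for all spheres not contained in $E$ or lying over $D$.

Let $H \subseteq X$ be the preimage of a general very ample divisor on $X/\Gamma$. For small $\delta > 0$, consider the closed set
\[
C = \{ x \in X \mid \mathrm{dist}(x,S) \le \delta \exp(-1/\mathrm{dist}(x,H)) \}.
\]
It is a neighborhood of $S \setminus H$, and it misses our spheres. Let $Z_0 \subseteq Z$ be the preimage of $(C \cup D)/\Gamma$. Let $E^\circ$ be the set of smooth points of $E$ which do not lie over $H$. Then $Z_0$ is a neighborhood of $E^\circ$, and $E \setminus E^\circ$ has real dimension at most two.

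\begin{lemma}\label{l:lift}
Let $J$ be a smooth, invariant almost complex structure on $X$ which equals $J_0$ on $C \cup D$. Then $J$ induces a smooth structure on $Z$. Every connected $J$-holomorphic curve in $X$ which is not contained in $S$ induces a $J$-holomorphic curve in $Z$. The same holds for domain-dependent $J$.
\end{lemma}
\begin{proof}
The tensor $J - J_0$ vanishes near a dense subset of $S$, so it vanishes to infinite order along $S$. By the {\L}ojasiewicz inequalities, the derivatives of the local identifications of $Z \setminus E$ with $X \setminus S$ grow at most polynomially near $E$, and the distance to $S$ is bounded by a positive power of the distance to $E$. Hence $J - J_0$ extends smoothly by zero over $E$.

Since $X/\Gamma$ is $\Q$-factorial, $Z$ is the blow-up of an ideal with zero set $S/\Gamma$. Let $f$ be a vector of local generators. For a $J$-holomorphic $u$, infinite order vanishing and the {\L}ojasiewicz inequality give $|\bar{\partial}(f \circ u)| \le c|f \circ u|$. By the similarity principle, $f \circ u = z^n h$ near a zero, with $h$ non-vanishing and of class $W^{1,p}$, $p > 2$. So the map to $Z$ extends in the class $W^{1,p}$, and is smooth by elliptic regularity.
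\end{proof}

We call such a $J$ \define{adapted} if it is tamed by $\omega_X$ on $X$ and by all $\omega_{\epsilon'}$ on $Z$. These conditions are convex in the Cayley transform at $J_0$, so the space of adapted structures is contractible. The stretching in Lemma~\ref{l:stretch} can be done within this space.

\begin{lemma}\label{l:spheres}
For a generic finite-dimensional family $J_b$ of adapted structures, the set of pairs $(b,x)$ such that $x \in Z$ lies on a $J_b$-sphere not contained in $E$ has codimension at least four.
\end{lemma}
\begin{proof}
Simple spheres which leave $Z_0$ are generically regular, of index zero. A sphere inside $Z_0$ is algebraic. If it is not in $E$, let $R \subseteq C \cup D$ be an irreducible curve over it, so that $R \not\subseteq S$. If $R \not\subseteq D$, then $R \subseteq C$. But $R$ meets the ample divisor $H$, and at such a point it would have contact of infinite order with $S$. This is impossible, so $R \subseteq D$. Finally, $D/\Gamma$ contains only countably many rational curves.
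\end{proof}

\begin{lemma}\label{l:meridian}
A meridian of $E_i$ has non-trivial monodromy in the covering $X \setminus S \rightarrow Z \setminus E$.
\end{lemma}
\begin{proof}
Otherwise the normalization of $Z$ in the function field of $X$ is \'etale over the generic point of $E_i$. This gives an exceptional divisor of discrepancy zero over the smooth variety $X$.
\end{proof}

A solution $u$ of a Cauchy-Riemann problem in $Z$ with adapted structures $J_z$ is \define{good} if it is regular, it meets $E$ only in $E^\circ$ and transversally, and no point $u(z)$ lies on a $J_z$-sphere not contained in $E$.

\begin{proposition}\label{p:orbifold}
For generic adapted data, there are no polygons of negative expected dimension, all rigid polygons are good, and no sphere meets a Hamiltonian chord. The rigid polygons disjoint from $E$ compute $\cF([X/\Gamma])$.
\end{proposition}
\begin{proof}
Every polygon passes through the region near the Lagrangians, where the data may be varied freely. The usual arguments therefore make the moduli spaces regular and their interior $1$-jet evaluation maps transverse, also to the evaluation maps of simple spheres \cite{HS, CM}. Tangency to $E$, meeting $E \setminus E^\circ$, and meeting a sphere as in Lemma~\ref{l:spheres} are all conditions of codimension at least two. Chords miss $E$, and miss the other spheres for dimension reasons.

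Pull the data back to $X$. By Lemma~\ref{l:lift}, a polygon in $X$ projects to a polygon in $Z$. It has the same expected dimension, since the gradings on both sides come from the same volume form. If that dimension is zero, the projection is good, and so by Lemma~\ref{l:meridian} it misses $E$. Conversely, polygons in $Z \setminus E$ lift to $X$. Disc and sphere bubbles on these polygons would also project to $Z$, so there are none. Thus the moduli spaces in $X$ are regular and compact below the energy bound, and their counts are unchanged by a small generic equivariant perturbation.
\end{proof}

\section{The symplectic McKay correspondence}\label{s:mckay}

In this section, we compute $\cF(Z)$ using a small generic perturbation $J'$ of the adapted data $J$. As $J'$ tends to $J$, rigid $J'$-polygons converge to good $J$-polygons with trees of spheres attached along $E$. Our task is to organize their contributions.

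Fix bounds on the weight and on the number of inputs, and take $A$ large in comparison. All solutions below have weight within the bound, and all equalities are modulo terms of higher weight. Only spheres of bounded area are then relevant. Let
\[
\mathsf{K} = \{ T^\ell r^a \ne 1 \mid \ell - \epsilon' \cdot a \ge 0 \text{ for all } \epsilon' \in \Delta \}.
\]
The monomial of a holomorphic sphere lies in $\mathsf{K}$, and the weights of the elements of $\mathsf{K}$ have a minimum $\hbar > 0$.

Let $\mathsf{H}_+$ be the space of holomorphic maps $\{ |z| \le 2 \} \rightarrow \C^3$. Let $\mathsf{H}_-$ be the space of holomorphic maps $\{ |z| \ge 3/2 \} \cup \{\infty\} \rightarrow \C^3$ vanishing at infinity. Both are taken of class $W^{2,2}$. A holomorphic map $v$ of this class on the annulus $1 \le |z| \le 2$ has Laurent parts $v_\pm \in \mathsf{H}_\pm$, and the operator $v \mapsto v_-$ is compact.

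\begin{definition}\label{d:disc}
A \define{disc problem} with $q \ge 1$ discs consists of the following data:
\begin{itemize}
\item an oriented, finite-dimensional manifold $B$, and a number $\ell_0$;
\item for $1 \le j \le q$, smoothly in $b \in B$, a holomorphic co-ordinate ball $W_{b,j} \subseteq Z_0$ which meets $E$ in a co-ordinate hyperplane contained in $E^\circ$, and adapted structures $J_{b,j,z}$ for $|z| \le 2$;
\item a smooth map $(g,f)$ from an open subset of $B \times \mathsf{H}_-^q$ to $\mathsf{H}_+^q \times \R^{\dim B}$.
\end{itemize}
A \define{solution} is a point $b$ and a tuple $v = (v_1, \ldots, v_q)$ of $J$-holomorphic maps $\{ |z| \le 2 \} \rightarrow Z$ such that:
\begin{enumerate}
\item $v_j$ maps the annulus into $W_{b,j} \setminus E$, winding once around $E$, and for $z$ in the annulus no relevant $J_{b,j,z}$-sphere passes through $v_j(z)$;
\item $v_+ = g(b, v_-)$ and $f(b, v_-) = 0$.
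\end{enumerate}
Its monomial is $T^{\ell} r^{a}$, with $a = \sum a(v_j)$ and $\ell = \ell_0 + \sum \ell(\hat{v}_j)$, where $\hat{v}_j$ is obtained by capping off $v_j$ inside $W_{b,j}$.
\end{definition}

Up to a compact operator, the linearization of these equations is the Cauchy-Riemann operator together with $\xi \mapsto \xi_+$. This is equivalent to an operator on the bundles $\hat{v}_j^*TZ \otimes \mathcal{O}(-1)$ over $\P^1$. So it has index zero, and its determinant line is oriented by the complex orientation and that of $B$. By Lemma~\ref{l:meridian}, \emph{every solution meets $E$}. After perturbing $J$ and adding small generic constants to $g$ and $f$, all solutions are good, and in particular they are countable in number. Indeed, the universal moduli space for this perturbation consists of holomorphic discs with no boundary condition, and interior $1$-jet evaluation is a submersion on it.

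By unique continuation, a solution is determined by $(b, v_-)$. We topologize the set of solutions accordingly. By Gromov compactness, convergence in this topology means convergence up to sphere bubbles in $|z| < 1$, and the set of solutions is locally compact. We likewise topologize rigid $J$-polygons by convergence up to sphere bubbles. They form a compact set.

Let $\cK$ be a compact open set of solutions of either kind. Perturb $J$ to a nearby generic $J'$ which is no longer adapted; for a disc problem, do so only over $|z| < 1$. Let $N(\cK)$ be the signed sum of the monomials of the $J'$-solutions in a small neighborhood of $\cK$. No solutions cross the boundary of that neighborhood, and spheres do not bubble off in generic one-parameter families. Hence $N(\cK)$ is well defined, additive in $\cK$, and unchanged by small changes in the problem.

Call a solution of a disc problem \define{small} if each $v_j$ has image in $W_{b,j}$. Then $v_- = 0$, and the monomial is $T^{\ell_0} r_{i_1} \cdots r_{i_q}$, where $W_{b,j}$ meets $E_{i_j}$.

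\begin{lemma}\label{l:gap}
Near a compact set of small solutions, every solution is either small, or has monomial equal to that of a nearby small solution times an element of $\mathsf{K}$.
\end{lemma}
\begin{proof}
Consider solutions converging to a small solution. If no sphere bubbles off, the convergence is uniform, and they are eventually small. Otherwise the monomials differ by the product of the monomials of the bubbles.
\end{proof}

For each $i$, fix a \define{reference problem}. It has $q = 1$, $\ell_0 = 0$, $B$ a point and $J$ generic, and $g$ is constant, equal to a generic small disc crossing $E_i$ once. Choose $\eta_i > 0$ small, and different from the value of $\|v_-\|^2$ at every solution. We define
\[
\sigma_i = N(\{ \|v_-\|^2 \le \eta_i \}).
\]
Here we use a larger weight bound, so that the products below are defined to the required accuracy. The small solution contributes $r_i$, and all other terms arise from sphere bubbles. Hence
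\begin{equation}\label{e:mirrormap}
\sigma_i = r_i \, (1 + \text{a combination of monomials in } \mathsf{K}).
\end{equation}

We would like the contribution of a good solution to be a product of the $\sigma_i$. However, multiple covers may cause solutions of higher weight to accumulate at it. The next lemma accounts for them.

\begin{lemma}\label{l:cut}
Consider a polygon problem or a disc problem whose solutions are all good. Let $u$ be a solution of weight $w$ which meets $E$. Then $u$ has arbitrarily small compact open neighborhoods $\cK_u$, whose other members have weight at least $w + \hbar$, such that
\[
N(\cK_u) = \pm T^{\ell(u)} \sigma^{a(u)} \pm N(\cK') \pm N(\cK'').
\]
Here $\cK'$ and $\cK''$ are compact open sets of solutions of disc problems, all of whose members have weight at least $w + \hbar$.
\end{lemma}
\begin{proof}
Let $q$ be the number of points where $u$ meets $E$. Choose disjoint co-ordinate discs $\{ |z| \le 3 \}$ around them, so small that $u$ maps each into a ball as in Definition~\ref{d:disc}. Remove the discs $\{ |z| < 3/2 \}$. On what remains, impose the original equations and boundary conditions, with the original parameters $b$. For a polygon, $b$ is the modulus of the domain. For a strip, we also fix a slice for the translations.

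A solution $y$ of this outer problem near $u$ has Laurent parts $y_\pm$ on the annuli $3/2 \le |z| \le 3$. A linearized solution extends over the removed discs exactly when its negative parts vanish. So regularity of $u$ says that the linearized outer equations, together with $y \mapsto y_-$, form an isomorphism. By the implicit function theorem, the outer solutions near $u$ are parametrized by $y_-$, say with $y_+ = g(y_-)$ and $b = h(y_-)$.

Since $u$ is good, spheres can bubble off near $u$ only at the centers of the discs. So the solutions near $u$ are those of the disc problem
\[
v_+ = g(v_-), \qquad b - h(v_-) = 0, \qquad \ell_0 = \ell(u),
\]
near its small solution. For the same reason, we may compute their count with $J'$ equal to $J$ outside the unit discs. The linearized operator at a nearby $J'$-solution is obtained, up to homotopy, by gluing operators on spheres to the operator at $u$. Coherent orientations respect this gluing. So the two problems give the same count, up to the sign of $u$.

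Now deform the disc problem along a path. First replace $g(v_-)$ and $h(v_-)$ by $g(tv_-)$ and $h(tv_-)$, and let $t$ decrease to $0$. The result is a product of $q$ problems with constant $g$. Then move the balls, the discs $g$ and the structures $J$ to those of the reference problems. This is possible because each $E_i \cap E^\circ$ is connected. By Lemma~\ref{l:spheres}, along a generic path the annuli of the small solutions meet no sphere. Thus the small solutions form a compact arc.

Choose a small $\eta > 0$ which is not a value of $\|v_-\|^2$ at either end of the path. Let $\cK_u$ and $\cK_{\mathrm{end}}$ be the sets $\|v_-\|^2 \le \eta$ at the two ends. Let $\cK'$ be the set of solutions along the path with $\|v_-\|^2 = \eta$. It is the compact solution set of a disc problem with one more parameter and one more equation. The $J'$-solutions along the path with $\|v_-\|^2 \le \eta$ form a compact oriented one-manifold. Counting its boundary gives
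\[
N(\cK_u) = \pm N(\cK_{\mathrm{end}}) \pm N(\cK').
\]
The product of the sets defining the $\sigma_i$ has count $T^{\ell(u)} \sigma^{a(u)}$. Let $\cK''$ be the complement of $\cK_{\mathrm{end}}$ in this product. The assertions about weights follow from Lemma~\ref{l:gap}.
\end{proof}

Let $I$ be the span of the series $T^\ell \sigma^a$ with all $a_i \ge 0$ and $a \ne 0$.

\begin{proposition}\label{p:ideal}
For every compact open set $\cK$ of solutions of a disc problem, $N(\cK) \in I$. The same holds for every compact open set of rigid $J$-polygons which all meet $E$.
\end{proposition}
\begin{proof}
We use descending induction, in steps of $\hbar$, on a lower bound $w$ for the weights in $\cK$. If $w$ exceeds the weight bound, then $\cK$ is empty. In general, perturb the disc problem so that all solutions are good. The count is unchanged. The lower bound $w$ persists, because new solutions converge to old ones up to sphere bubbles.

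Every member of $\cK$ meets $E$, so Lemma~\ref{l:cut} applies to it. Finitely many of the sets $\cK_u$ cover $\cK$. Hence only finitely many $u \in \cK$ have weight less than $w + \hbar$. Choose disjoint neighborhoods $\cK_u \subseteq \cK$ of these. Each crossing with $E$ is positive, so the main terms $T^{\ell(u)} \sigma^{a(u)}$ lie in $I$. The induction hypothesis applies to the sets $\cK'$ and $\cK''$, and to the rest of $\cK$. This proves the first statement. The second follows by the same induction, using the first for $\cK'$ and $\cK''$.
\end{proof}

\begin{theorem}\label{t:mckay}
In the setting of Section~\ref{s:fukaya}, there are series $\sigma_1, \ldots, \sigma_m \in \cR$ of the form \eqref{e:mirrormap}, and an uncurved $A_\infty$ category $\cC$ over $\cR^+$ with free morphism modules of finite rank, such that
\[
\cC|_{r = 0} = \cF([X/\Gamma]) \qquad \text{and} \qquad \cC|_{r = \sigma} = \cF(Z).
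\]
If $1, \epsilon_1, \ldots, \epsilon_m$ are linearly independent over $\Q$, then $\cF(Z, \omega_\epsilon)$ is the base change of $\cC$ along an injective homomorphism $\cR^+ \rightarrow \Lambda$.
\end{theorem}
\begin{proof}
A good polygon disjoint from $E$ meets no sphere. So it is isolated, and contributes $\pm T^{\ell(u)}$. By Propositions~\ref{p:orbifold} and \ref{p:ideal}, each structure constant of $\mu_A$ is the corresponding orbifold structure constant plus an element of $I$, within our bounds.

Let the bounds tend to infinity with $A$, and pass to the ultrapower. The set $\mathsf{K}$ does not depend on $A$, so we obtain $\sigma_i \in \cR$ of the form \eqref{e:mirrormap}. The substitution $r \mapsto \sigma$ is then an automorphism of $\cR$. Define $\cC$ by applying its inverse to $\cF(Z)$. Each coefficient of $\cC$ depends on finitely many coefficients of $\cF(Z)$ and $\sigma$. Hence the structure constants of $\cC$ lie in $\cR^+$ and have the stated values at $r = 0$. Finally, under the independence assumption, distinct monomials have distinct weights, so $\cR \rightarrow \Lambda$ is injective.
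\end{proof}

\section{The quintic threefold}\label{s:quintic}

In this section, we make Sheridan's computation for the quintic equivariant.

Let $X = \{ x_1^5 + \cdots + x_5^5 = 0 \} \subseteq \P^4$, let $D = \{ x_1 \cdots x_5 = 0 \}$, and let $\Gamma \subseteq A_5$ permute the co-ordinates. The surface $\{ x_5 = 0 \}$ has an $A_4$-invariant holomorphic $2$-form, given by $x_1 + \cdots + x_4$. So no component of $D/\Gamma$ is uniruled. Taking fifth powers makes $X \setminus D$ a covering of the three-dimensional pair of pants, with group $G = \Z_5^5/(1, \ldots, 1)$. Write $e_j$ for the generators of $G$, set $e_P = \sum_{j \in P} e_j$ for $P \subseteq \{1, \ldots, 5\}$, and call $\sum \chi_j \in \Z_5$ the \define{level} of $\chi \in G$. As in \cite{Sh15}, choose an invariant $\omega_X$ which is pulled back from $\P^3$ outside a small neighborhood of $D$.

We use the following results of Sheridan \cite{Sh11, Sh15}.
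\begin{enumerate}
\item There is a $\Sym_5$-equivariant Lagrangian immersion into the pair of pants of the unit sphere $S^3$ of the standard representation. It is an equivariant perturbation of $S^3 \rightarrow \R\P^3$. Its lifts $V_\chi$, for $\chi \in G$, are embedded, and $V_\chi$ misses $V_{\chi'}$ unless $\chi' - \chi = e_P$ for some $P$.
\item The category spanned by the $V_\chi$ is the smash product of $G$ with the $G$-graded $A_\infty$ algebra $\mathsf{A} = \bigoplus_\chi \hom(V_0, V_\chi)$. At $T = 0$, its cohomology is the exterior algebra on odd generators $\theta_1, \ldots, \theta_5$. Here $\theta_j$ has $G$-degree $e_j$, and has degree $3/5$ for the fractional grading induced by the volume form.
\item In a minimal model, the value of $\mu^5$ on five copies of $\sum z_j \theta_j$ is
\[
\pm z_1 \cdots z_5 + T \sum_j \pm z_j^5 + O(T^2).
\]
\end{enumerate}
Sheridan lets his perturbations depend on the points mapping to $D$. This makes no difference modulo $T^2$. Indeed, a non-constant disc on $V_\chi$ meets $D$ at least five times, so no disc bubbles off in the continuation between his data and ours.

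We may take $V_0$ to be $A_5$-invariant. The immersion is given by five nowhere vanishing functions $y_j$ on $S^3$, permuted by $A_5$. A fifth root of $y_1$ is $A_4$-invariant, since $\Hom(A_4, \Z_5) = 0$, and its translates define an invariant lift. Then $\gamma V_\chi = V_{\gamma \chi}$.

Let $\tilde{A}_5$ be the preimage of $A_5 \subseteq \mathrm{SO}(4)$ in $\mathrm{Spin}(4)$, and let $\alpha$ be the class of this extension. Let $\hat{\Gamma} = \Z_5^3 \rtimes \Gamma$ act in the usual way on the Dwork quintics
\[
Y = \{ z_1^5 + \cdots + z_5^5 = \psi z_1 \cdots z_5 \}.
\]
The Batyrev mirror of $X$ is $X^* = Y/\Z_5^3$, so $X^*/\Gamma = Y/\hat{\Gamma}$. We write $D^b([Y/\hat{\Gamma}], \alpha)$ for the derived category of sheaves which are equivariant for the induced double cover of $\hat{\Gamma}$, with the central involution acting by $-1$.

Adjoin the translates of the brane $V_0$ to $\cF(X)$, as distinct objects labelled by $G \rtimes A_5$. This group permutes the labels freely. So we may choose the data among these objects $(G \rtimes A_5)$-equivariantly, and all the data $\Gamma$-equivariantly. Let $\cD$ be the $\Gamma$-equivariant category of the subcategory of $D^\pi(\cF(X) \otimes K)$ which they split-generate.

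\begin{proposition}\label{p:equivariant}
We have $\cD \simeq D^b([Y/\hat{\Gamma}], \alpha)$, for some $\psi \in K$ of valuation $-1$.
\end{proposition}
\begin{proof}
An element $\gamma \in A_5$ gives an isomorphism of branes $\gamma V_0 \cong V_0$ once it is lifted to the spin structure, and the two lifts give isomorphisms of opposite sign. By averaging, $V_0$ becomes an $\tilde{A}_5$-equivariant object on which the center acts by $-1$. In particular, $\mathsf{A}$ has a minimal model with a strict $A_5$-action. The stabilizer $A_4$ of the real line spanned by $\theta_j$ acts trivially on it. So, after changes of sign, $A_5$ permutes the $\theta_j$.

We now argue by deformation theory, as in \cite{SeiQ, Sh15}. The Hochschild cohomology of the exterior algebra has a basis of polyvector fields $z^n \theta_P$. Such a class has $|n|$ inputs and total degree $(2|n| + 3|P|)/5$. In degree $2$, we have $(|n|, |P|) = (5,0)$ or $(2,2)$. The classes which also preserve the $G$-grading are
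\[
z_1 \cdots z_5, \qquad z_j^5, \qquad z_i z_j \theta_i \theta_j.
\]
An even permutation exchanging $i$ and $j$ negates the last of these. So the $A_5$-invariants are spanned by $z_1 \cdots z_5$ and $\sum z_j^5$.

For $W = c\, z_1 \cdots z_5 + c' \sum z_j^5$, let $\mathsf{B}_W$ be an equivariant minimal model of the endomorphism algebra of the Koszul matrix factorization of $W$. It is an $A_\infty$ structure on the same graded algebra, and its $\mu^5$ has class $\pm W$ \cite{Dyc}. Compare $\mathsf{A}$ with $\mathsf{B}_W$ by induction on the power of $T$ and, for each power, on the number of inputs. The first difference is an invariant cocycle of degree $2$. We remove it by adjusting $c$ and $c'$ and applying an invariant change of co-ordinates. Hence $\mathsf{A} \cong \mathsf{B}_W$ equivariantly, for some $c, c' \in \F[[T]]$. By (3), these have valuations $0$ and $1$. In particular, $Y = \{ W = 0 \}$ is smooth.

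Taking smash products identifies the $V_\chi$ with the twists of the residue field. These split-generate the category of $\Z_5^3$-equivariant graded matrix factorizations of $W$ \cite{Dyc, Sh15}. The residue field is $\Gamma$-equivariant, while $V_0$ is equivariant with twist $\alpha$, so the two $\Gamma$-actions differ by $\alpha$. The result now follows from Orlov's equivalence between graded matrix factorizations of $W$ and $D^b(Y)$ \cite{Orl}, in its equivariant form \cite{Hir}.
\end{proof}

Let $O \subseteq G$ be a $\Gamma$-orbit, and let $\rho$ be an irreducible $\alpha$-projective representation of the stabilizer of some $\chi \in O$. Let $V_{O,\rho} \in \cD$ be the object induced from $V_\chi \otimes \rho$. These objects split-generate $\cD$. By (1), distinct spheres of the same level are disjoint. Since $A_5$ preserves the orientation of $S^3$, it follows that $\Ext^*(V_{O,\rho}, V_{O,\rho}) = H^*(S^3)$, and that distinct objects $V_{O,\rho}$ of the same level are orthogonal.

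\begin{lemma}\label{l:positive}
There is a composition $\Phi$ of twists along objects $V_{O,\rho}$ such that $\Hom(\mathrm{id}, \Phi) = 0$ in the derived category of $\cD$-bimodules.
\end{lemma}
\begin{proof}
Under Orlov's equivalence, the grade shift $\tau$ becomes $\mathsf{T}_0 \circ (- \otimes \mathcal{O}(1))$, where $\mathsf{T}_0$ is the twist along $\mathcal{O}_Y$ \cite[Proposition~5.8]{BFK}. The sheaf $\mathcal{O}_Y$ corresponds to a shift of the residue field. Set $\mathsf{T}_i = \tau^i \mathsf{T}_0 \tau^{-i}$. Since $\tau^5 = [2]$,
\[
\mathsf{T}_4 \cdots \mathsf{T}_1 \mathsf{T}_0 \cong (- \otimes \mathcal{O}(-5))[2].
\]
Each $\mathsf{T}_i$ lifts to $\cD$ as the composition of the twists along the $V_{O,\rho}$ of one level. Let $\Phi$ be the fourth power of the composition of these five lifts. Then $\Phi[-8]$ sends sheaves to sheaves, so its kernel is a sheaf. Hence $\Hom(\mathrm{id}, \Phi)$ is an $\Ext^8$ between sheaves on a smooth six-dimensional orbifold, and it vanishes.
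\end{proof}

\section{Applications to mirror symmetry}\label{s:mirror}

We now combine Theorem~\ref{t:mckay} with Proposition~\ref{p:equivariant}. Some of the $V_\chi$ meet the fixed locus, so we must first produce enough free spheres.

For an orbit $O$, let $\tau_O$ be the product of the Dehn twists along the disjoint spheres $V_\chi$, $\chi \in O$. The stabilizers act orthogonally on these spheres, and the model twist commutes with $\mathrm{O}(4)$. So $\tau_O$ can be chosen to commute with $\Gamma$ and to be supported in $X \setminus D$. It then sends free spheres to free spheres. Orient the $V_\chi$ as lifts of $S^3$, and set $v_O = \sum_{\chi \in O} [V_\chi] \in H_3(X; \Q)$.

\begin{lemma}\label{l:free}
For every orbit $O$, there is a free sphere $\tilde{L}_O$ with $v_O \cdot [\tilde{L}_O] \ne 0$. It is obtained from some $V_\chi$ by a composition of maps $\tau_{O'}$.
\end{lemma}
\begin{proof}
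The stabilizer of $\chi_0 = (0,0,1,2,3)$ in $\Sym_5$ is generated by a transposition, so $V_{\chi_0}$ is free. Let $M$ be the span of the classes $\sum_\gamma \gamma [\tilde{L}]$, where $\tilde{L}$ runs over the images of $V_{\chi_0}$ under compositions of the maps $\tau_{O'}$. It is stable under these maps. On an invariant class $x$, the Picard-Lefschetz formula reads
\[
\tau_O(x) = x \pm \frac{v_O \cdot x}{|O|} \, v_O.
\]
So if $v_{O'} \in M$ and $v_O \cdot v_{O'} \ne 0$, then $v_O \in M$.

By (2), the intersection numbers $V_\chi \cdot V_{\chi + e_j}$ are all equal to the same sign, and there are no other intersections between consecutive levels. Hence $v_O \cdot v_{O'} \ne 0$ whenever $\chi \in O$ and $\chi + e_j \in O'$. The $e_j$ generate $G$, so $M$ contains every $v_{O'}$. Each $v_O$ pairs non-trivially with one of these, and hence with one of the classes $[\tilde{L}]$.
\end{proof}

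From now on, the objects of $\cF(Z)$ are the images $L_O$ and $L'_O$ of the free spheres $\tilde{L}_O$ and $\tau_O(\tilde{L}_O)$.

\begin{theorem}\label{t:hms}
Let $X$ be the Fermat quintic and let $\Gamma \subseteq A_5$. Let $Z$ and $Z^*$ be projective crepant resolutions of $X/\Gamma$ and $X^*/\Gamma$, for example $\Gamma$-$\Hilb(X)$ and $\Gamma$-$\Hilb(\tilde{X}^*)$. Let $\epsilon$ be admissible, with $1, \epsilon_1, \ldots, \epsilon_m$ linearly independent over $\Q$.
\begin{enumerate}
\item There is a smooth and proper category over $K[[r_1, \ldots, r_m]]$ whose special fiber is Morita equivalent to $D^b([Y/\hat{\Gamma}], \alpha)$, and whose generic fiber is Morita equivalent to $\cF(Z, \omega_\epsilon)$ over a common extension field. In particular, $\cF(Z, \omega_\epsilon)$ is smooth and proper.
\item If $\Gamma$ does not contain $\Z_2 \times \Z_2$, then there is a smooth, projective Calabi-Yau threefold $Z'$ over $\Lambda$, deformation equivalent to $Z^*$, with
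\[
D^\pi \cF(Z, \omega_\epsilon) \simeq D^b(Z').
\]
\item If $\Gamma$ contains $\Z_2 \times \Z_2$, then there is no such $Z'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $\hat{R} = K[[r_1, \ldots, r_m]]$, and extend the family $\cC$ of Theorem~\ref{t:mckay} to $\hat{R}$. Its generic fiber and $\cF(Z, \omega_\epsilon)$ are both obtained by field extension from $\cC$ over the fraction field of $\cR^+$.

\medskip\noindent
\define{Step 1: generation.} By \cite[Corollary~17.17]{Sei}, a Dehn twist acts on objects of the exact Fukaya category as the algebraic twist. For spheres, these isomorphisms lift over $\F[[T]]$, because the obstructions lie in $H^1(S^3) = 0$. So our free spheres are twisted complexes in the $V_\chi$, and $L \mapsto \bigoplus_\gamma \gamma \tilde{L}$ embeds $\cF([X/\Gamma]) \otimes K$ fully faithfully in $\cD$. Moreover, there are exact triangles
\begin{equation}\label{e:triangle}
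\bigoplus_\rho \hom(V_{O,\rho}, L_O) \otimes V_{O,\rho} \longrightarrow L_O \longrightarrow L'_O.
\end{equation}
The complex $\hom(V_{O,\rho}, L_O)$ has Euler characteristic $\pm (\dim \rho) \, v_O \cdot [\tilde{L}_O] \ne 0$. Hence the $L_O$ and $L'_O$ split-generate $\cD$.

Regard each $V_{O,\rho}$ as a finite-dimensional module over $\cC|_{r = 0}$. It has $\Ext^1 = \Ext^2 = 0$, so it deforms uniquely to a module over $\cC$. Let $\cC^+$ be the category obtained by adjoining these modules to $\cC$. Its morphism complexes are complete, with finite-dimensional cohomology at $r = 0$. By homological perturbation, we may take them free of finite rank over $\hat{R}$.

Over $\hat{R}$, the cone of the evaluation map in \eqref{e:triangle} is a deformation of $L'_O$. Since $\Ext^1(L'_O, L'_O) = 0$, it is isomorphic to $L'_O$. So \eqref{e:triangle} holds on the generic fiber. The Euler characteristics are unchanged, so each $V_{O,\rho}$ is split-generated there by $L_O$ and $L'_O$. Thus $\cC$ and $\cC^+$ have Morita equivalent generic fibers.

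\medskip\noindent
\define{Step 2: smoothness.} We use Seidel's argument with iterated twists \cite{SeiQ}. Form the composition $\Phi$ of Lemma~\ref{l:positive} as a bimodule over $\cC^+$. The natural map from the diagonal bimodule to $\Phi$ has perfect cone. The complex of bimodule maps from the diagonal to $\Phi$ is a product of free $\hat{R}$-modules of finite rank, and its reduction at $r = 0$ has no cohomology in degree zero. By completeness, neither does the complex itself. So the natural map vanishes, and the diagonal is a summand of a perfect bimodule. Thus $\cC^+$ is smooth and proper over $\hat{R}$. This proves (1).

\medskip\noindent
\define{Step 3: the untwisted case.} Suppose that $\Gamma$ does not contain $\Z_2 \times \Z_2$. Its Sylow subgroups are then cyclic, so $H^2(\Gamma, K^*) = 0$ and $\cD \simeq D^b([Y/\hat{\Gamma}])$. By \cite{BKR}, this is the derived category of one projective crepant resolution of $Y/\hat{\Gamma}$. By \cite{Bri}, all such resolutions are derived equivalent. Hence $\cD \simeq D^b(Z^*)$.

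We have $H^1(\mathcal{O}_{Z^*}) = H^2(\mathcal{O}_{Z^*}) = 0$, so $HH^2(\cD) = H^1(Z^*, T_{Z^*})$. The universal deformation of $Z^*$ has a smooth base, by the Bogomolov-Tian-Todorov theorem, and it is projective. The objects of $\cC^+|_{r = 0}$ have $\Ext^1 = \Ext^2 = 0$, so they extend to perfect complexes on it. The full subcategory $\mathcal{B}$ on these complexes is a deformation of $\cC^+|_{r = 0}$. Its Kodaira-Spencer map is the above isomorphism \cite[Appendix~A]{PS}.

It follows that $\cC^+$ is a pullback of $\mathcal{B}$. Indeed, suppose the two agree to some order in $r$. Their difference at the next order is a Hochschild $2$-cocycle. We make it exact by adjusting the map between the bases, and then remove it by a change of co-ordinates. In a minimal model this change has no term of length zero, since $\Ext^1 = 0$ for each object.

Thus the generic fiber of $\cC^+$ is a full subcategory of $D^b(Z_\eta)$, where $Z_\eta$ is the generic fiber of a deformation of $Z^*$ over $\hat{R}$. By Step~2, it split-generates an admissible subcategory. A connected Calabi-Yau variety has no non-trivial semiorthogonal decomposition, so this is all of $D^b(Z_\eta)$.

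The structure constants of $\cC$ lie in a countable subfield $F_0$ of the fraction field of $\cR^+$. The variety $Z_\eta$ and its Morita equivalence with $\cC$ are defined over a countable extension $F_1$ of $F_0$. Since $\Lambda$ is uncountable and algebraically closed, the embedding $F_0 \rightarrow \Lambda$ of Theorem~\ref{t:mckay} extends to $F_1$. Base change gives $Z'$, and proves (2).

\medskip\noindent
\define{Step 4: the twisted case.} The Euler characteristic of Hochschild homology is constant in a smooth and proper family. So for $\cF(Z, \omega_\epsilon)$ it is the same as for $\cD$. Apply the orbifold formula of \cite{Bar} to the double cover of $\hat{\Gamma}$, and subtract the untwisted part. This gives
\[
\frac{1}{|\hat{\Gamma}|} \sum_{gh = hg} \varepsilon(g,h) \, \chi(Y^g \cap Y^h),
\]
where $\varepsilon(g,h) = \pm 1$ is the commutator of lifts of $g$ and $h$. For a deformation of $Z^*$, the Euler characteristic is the same sum without the signs.

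We have $\varepsilon(g,h) = -1$ exactly when the images of $g$ and $h$ in $\Gamma$ generate $\Z_2 \times \Z_2$. In that case $Y^g \cap Y^h$ is finite, because finite abelian subgroups of $\SL_2$ are cyclic. For $g = (12)(34)$ and $h = (13)(24)$ it is non-empty, since the line $\{ (x:x:x:x:y) \}$ meets $Y$. So the two sums differ when $\Gamma$ contains $\Z_2 \times \Z_2$. This proves (3).
\end{proof}

\begin{remark}
When $\Gamma = \Z_5$, the action is free and $m = 0$. Theorem~\ref{t:hms} then identifies the Fukaya category of $X/\Z_5$ with the derived category of $\tilde{X}^*/\Z_5$ itself, with no genericity assumption.
\end{remark}

\begin{remark}
The diamonds printed in \cite[Section~8]{Sta} for $\Z_2 \times \Z_2$, $A_4$ and $A_5$ are mirror, and need correction. Consider the sum of the orbifold Euler numbers of $X/\Gamma$ and $\tilde{X}^*/\Gamma$. The commuting pairs which generate a cyclic group cancel, by \cite[Theorem~6.1]{Sta} and the Lefschetz formula. The remaining pairs have finite fixed loci, non-empty on $X$, as in Step~4. Hence $\chi(Z) + \chi(Z^*) > 0$ for these three groups, in agreement with \cite{EGZ}.
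\end{remark}

\end{document}
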